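\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remarks}[subsection]{Remarks}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label={\rm(\roman*)}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\bO}{\mathbf{O}}
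\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Brnr}{\operatorname{Br}_{\mathrm{nr}}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mat}{\operatorname{M}}

\begin{document}
\title[Norms and the Merkurjev--Suslin Theorem]{Norms and the Merkurjev--Suslin Theorem over Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} Over a field with enough roots of unity, the $p$--torsion of the Brauer group is generated by cyclic algebras of degree $p$. We show that this has no global counterpart, even if norms along arbitrary ramified covers are allowed, and even if cyclic algebras are replaced by all algebras of bounded index. For every prime $p$ and every bound we construct smooth complex varieties, affine as well as projective, with a Brauer class of order $p$ which is not a sum of corestrictions of unramified classes whose index satisfies the bound. The class is also not a sum of corestrictions of cyclic algebras of any degree, or of Clifford algebras. For index $p$ the examples have dimension $2p^2+2$. The norm residue theorem fails in the same way in every degree $n\geq 2$. The obstruction is a linear relation among Milnor operations.
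\medskip

\tableofcontents

\section*{Introduction}
{%
\renewcommand{\thesubsection}{\Alph{subsection}}
Much of what is known about the Brauer group of a field rests on the fact that it is generated by very small algebras. If $F$ is a field containing $\CC$ and $p$ is a prime, then
\begin{enumerate}
\item every class of order $2$ in $\Br(F)$ is the class of a Clifford algebra, by Merkurjev's theorem \cite{Me},
\item every class of order $p$ in $\Br(F)$ is a sum of classes of cyclic algebras of degree $p$, by the Merkurjev--Suslin theorem \cite{MS}, and
\item every class in $H^n(F,\ZZ/p)$ is a sum of cup products of classes of degree one, by the norm residue theorem of Rost and Voevodsky \cite{Vo}.
\end{enumerate}
The oldest case of (ii) is Albert's theorem that an algebra of degree $4$ and period $2$ is a tensor product of two quaternion algebras. Gille, Neher and Ruether found the form which this takes over a scheme. By \cite[Thm.~D]{GNR}, an Azumaya algebra of degree $4$ with a quadratic pair is the \emph{norm} of a quaternion algebra along an \'etale cover of degree $2$. Their norm functor globalizes those of Knus--Ojanguren \cite{KO} and Ferrand \cite{Fe}. It specializes to the tensor product when the cover is split, and it induces the corestriction on Brauer groups \cite[Prop.~C]{GNR}.

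This suggests that (i)--(iii) should be globalized by replacing sums with norms. \'Etale covers cannot be enough, since a simply connected variety may have a large Brauer group. However, the corestriction is defined along every finite locally free morphism, and ramified covers produce many more classes. For instance, they produce all classes of odd prime order on a Kummer surface from cyclic algebras, see Example \ref{ex_kummer}. So we ask whether every Brauer class is a norm of cyclic algebras, or at least of algebras whose size is bounded in terms of its order.

The earlier results we know of do not allow norms. Hoobler extended (ii) to semilocal rings \cite{Ho}. Parimala and Sridharan showed that (i) fails for some curves over $p$--adic fields \cite{PS}, and Auel repaired it for these curves and for surfaces over finite fields by using forms with values in line bundles \cite{Au}. Antieau and Williams used topology to bound from below the degree of an Azumaya algebra in a given class, see for example \cite{AW}. Bounds on the degree or the index do not answer our question, because a norm along a cover of degree $d$ can raise the index to the power $d$, and $d$ is arbitrary.

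In this paper we show that the answer is negative, whatever bound is chosen. Our first result concerns function fields. For a finitely generated field $K/\CC$ we write $\Brnr(K)\subseteq \Br(K)$ for the unramified Brauer group, which is the Brauer group of any smooth projective model.

\begin{thm}\label{thm_A}
Let $p$ be a prime and let $e\geq 1$. There is a finitely generated field $K/\CC$ and a class $\alpha\in \Brnr(K)$ of order $p$ which cannot be written as
\[
\alpha=\cores_{L_1/K}(\beta_1)+\dots+\cores_{L_m/K}(\beta_m)
\]
with finite extensions $L_j/K$ and classes $\beta_j\in\Brnr(L_j)$ whose indices are not divisible by $p^{e+1}$. For $e=1$ we may take $K$ of transcendence degree $2p^2+2$.
\end{thm}

The class $\alpha$ is a sum of symbols by (ii). The theorem says that their ramification cannot be removed by passing to finite extensions, nor by grouping them into algebras of bounded index. Over schemes, and in particular over rings, we obtain the following.

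\begin{thm}\label{thm_B}
Let $p$ be a prime and let $e\geq 1$. There is a smooth complex variety $X$, which may be chosen to be affine or to be projective, and an Azumaya algebra $\cA$ of period $p$ on $X$ with the following property. The class $[\cA]$ does not lie in the subgroup of $\Br(X)$ generated by the classes $\cores_{T/X}[\cB]$, where $T\to X$ runs over all finite locally free morphisms and $\cB$ runs over
\begin{enumerate}
\item all Azumaya algebras on $T$ of constant degree not divisible by $p^{e+1}$,
\item all cyclic algebras on $T$, of any degree, and
\item all Clifford algebras of regular quadratic forms on $T$, of any rank.
\end{enumerate}
For $e=1$ we may take $X$ of dimension $2p^2+2$.
\end{thm}

Thus one algebra, the generic symbol, generates the $p$--torsion of the Brauer groups of all fields over $\CC$, while no finite list of algebras does so for smooth $\CC$--algebras, even with the help of norms. Both theorems are proved in \ref{sec_proofs}.

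The obstruction comes from the Milnor operations $Q_0,Q_1,Q_2,\dots$ on mod $p$ cohomology. A Brauer class $\alpha$ on a smooth variety $X$ has a topological invariant $\xi(\alpha)\in H^3(X,\FF_p)$. For $k\geq 2$ we call $\alpha$ \emph{$k$--reducible} if
\[
Q_k\,\xi(\alpha)\ \in\ Q_1(\ker Q_0)+\dots+Q_{k-1}(\ker Q_0).
\]

\begin{prop}\label{prop_C}
Let $k\geq 2$.
\begin{enumerate}
\item\label{prop_C_i} The $k$--reducible classes form a subgroup, and the corestriction of a $k$--reducible class along an alteration is $k$--reducible.
\item\label{prop_C_ii} Classes of cyclic algebras and of Clifford algebras are $k$--reducible.
\item\label{prop_C_iii} For each $e\geq 1$ there is an integer $k(p,e)\geq 2$ such that all classes of index not divisible by $p^{e+1}$ are $k$--reducible for $k\geq k(p,e)$. We may take $k(p,1)=2$.
\item\label{prop_C_iv} There are smooth affine and smooth projective varieties of dimension $2p^k+2$ with a class of order $p$ which is not $k$--reducible.
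\end{enumerate}
\end{prop}

Part \ref{prop_C_i} is Proposition \ref{prop_stable}, part \ref{prop_C_ii} is Propositions \ref{prop_cyclic} and \ref{prop_clifford}, part \ref{prop_C_iii} is Proposition \ref{prop_index}, and part \ref{prop_C_iv} is Proposition \ref{prop_examples}. The point of \ref{prop_C_iii} is that the cohomology of $B\PGL_s$ is a noetherian module over a ring of Chern classes, which forces a linear relation among the classes $Q_i\xi$. The point of \ref{prop_C_iv} is that the Eilenberg--MacLane space $K(\ZZ/p,2)$ satisfies no such relation. The same contrast gives the following, which is Theorem \ref{thm_higher}.

\begin{thm}\label{thm_D}
Let $p$ be a prime and let $n\geq 2$. There is a smooth affine complex variety $X$ of dimension $2p^n+n-1$ and a class in $H^n(X,\ZZ/p)$ which is not a sum of traces, along finite locally free morphisms, of cup products of classes of degree one. No finite list of characteristic classes of linear algebraic groups can take the place of the cup product.
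\end{thm}

Several of our tools are borrowed. Steenrod operations as obstructions to algebraic constructions go back to Atiyah and Hirzebruch \cite{AH}, and their link with complex cobordism to Totaro \cite{To}. Benoist and Ottem \cite{BO} used their behaviour under Gysin maps to show that a class is not a pushforward from a variety of smaller dimension. The classes $Q_i\xi$ on $B\PGL_s$ have been studied by Gu \cite{Gu}, and the relation of Lemma \ref{lem_dickson} is classical. What we add is the observation that a \emph{relation} among the $Q_i\xi$ survives corestriction, together with the comparison between $B\PGL_s$ and $K(\ZZ/p,2)$.

Our results have limits. We do not have an explicit value of $k(p,e)$ for $e\geq 2$. We do not know the smallest transcendence degree in Theorem \ref{thm_A}; it is at least $3$ by de Jong's period--index theorem \cite{dJ}. Finally, the obstruction vanishes on small open sets. It therefore says nothing about the cyclicity problem over fields \cite[Problem 1.1]{ABGV}, which was recently solved in degree $5$ by Belmans and Van den Bergh \cite{BV}.

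Section \ref{sec_prelim} collects the facts we need about Brauer groups and Milnor operations. Section \ref{sec_obstruction} introduces the obstruction and shows that it is compatible with norms. Section \ref{sec_relation} proves that it vanishes on small algebras, and Section \ref{sec_examples} constructs classes on which it does not vanish. Section \ref{sec_higher} treats higher degrees. Appendix \ref{app_varieties} contains the general lemmas which turn topological examples into varieties.
}

\section{Preliminaries}\label{sec_prelim}

\subsection{Conventions}\label{sec_conventions}
We fix a prime $p$. A \emph{variety} is an integral quasi-projective $\CC$--scheme. An \emph{alteration} of a smooth variety $X$ is a projective, surjective, generically finite morphism $Y\to X$ from a smooth variety $Y$. For a $\CC$--scheme $X$ of finite type, $H^*(X,\Lambda)$ is the singular cohomology of $X(\CC)$. When $\Lambda$ is finite we identify it with \'etale cohomology, and we identify $\bmu_m$ with $\ZZ/m$ by means of $e^{2\pi i/m}$. If no coefficients are shown, they are $\FF_p$.

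We set $\Br(X)=H^2_{\text{\'et}}(X,\GG_m)$. Let $X$ be a smooth variety with function field $K$. Then $\Br(X)$ is a torsion group which injects into $\Br(K)$, each of its elements is the class of an Azumaya algebra, and it equals $\Brnr(K)$ if $X$ is projective, see \cite[\S3.5, \S4.2, \S6.2]{CTS}. The \emph{index} of a class in $\Br(X)$ is its index in $\Br(K)$.

\subsection{Corestriction}
If $f\colon T\to X$ is finite locally free, the norm $f_*(\GG_m)\to\GG_m$ induces the corestriction
\[
\cores_{T/X}\colon \Br(T)=H^2_{\text{\'et}}(X,f_*(\GG_m))\longrightarrow \Br(X),
\]
which commutes with base change \cite[\S3.8]{CTS}. If $f$ is \'etale, then $\cores_{T/X}[\cB]$ is the class of the norm algebra $N_{T/X}(\cB)$ by \cite[Prop.~C]{GNR}.

\subsection{Cyclic Algebras and Clifford Algebras}\label{sec_algebras}
Let $\chi_1\in H^1(Y,\ZZ/m)$ and $\chi_2\in H^1(Y,\bmu_m)$. Twisting $\Mat_m$ by means of the usual embedding of $\ZZ/m\times\bmu_m$ in $\PGL_m$ gives the \emph{cyclic algebra} $(\chi_1,\chi_2)$. Up to sign, its Brauer class is the image of $\chi_1\cup\chi_2\in H^2(Y,\bmu_m)$. The symbol algebra of two units is a special case.

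A regular quadratic form $q$ of rank $n$ on $Y$ is an $\bO_n$--torsor. The ring $H^*(B\bO_n,\FF_2)$ consists of the symmetric polynomials in classes $x_1,\dots,x_n$ of degree one, and $w_2=\sum_{i<j}x_ix_j$ defines a class $w_2(q)\in H^2(Y,\bmu_2)$. By the \emph{Clifford algebra} of $q$ we mean the full Clifford algebra if $n$ is even and its even part if $n$ is odd. If $Y$ is a smooth variety, its Brauer class is the image of $w_2(q)$. Indeed, this can be checked over the function field. There $q=\langle a_1,\dots,a_n\rangle$, and both classes are $\sum_{i<j}(a_i,a_j)$ because $-1$ is a square.

\subsection{The Topological Invariant}\label{sec_xi}
Let $Y$ be a smooth variety and let $\beta\in\Br(Y)$. Choose $m$ and a class $b\in H^2(Y,\ZZ/m)$ mapping to $\beta$, and let $\partial_m\colon H^2(Y,\ZZ/m)\to H^3(Y,\ZZ)$ be the Bockstein map. Two choices of $b$ differ by the Chern class of a line bundle, so $\partial_m(b)$ does not depend on $b$. It does not change when $m$ is replaced by a multiple. We define
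\[
\xi(\beta)\in H^3(Y)
\]
to be the reduction of $\partial_m(b)$ modulo $p$. The map $\xi$ is additive, commutes with pullback, and vanishes on classes of order prime to $p$.

If $\beta$ is the class of an Azumaya algebra of degree $s$, we may take for $b$ the boundary of its torsor under $1\to\bmu_s\to\SL_s\to\PGL_s\to1$. Hence $\xi(\beta)$ is the pullback, under the classifying map, of a universal class $\xi_s\in H^3(B\PU(s))$. This class is also the reduction of an integral class.

\subsection{Milnor Operations}\label{sec_milnor}
The Milnor operation $Q_i$, for $i\geq 0$, is a stable operation on mod $p$ cohomology of degree $2p^i-1$, see \cite{Mi}. The operation $Q_0$ is the Bockstein, so it kills reductions of integral classes. Each $Q_i$ is a derivation of odd degree, and
\begin{equation}\label{eq_degree_one}
Q_i(x)=(Q_0x)^{p^i}\qquad\text{for $x$ of degree one.}
\end{equation}
The spaces $BU(n)$ and their Thom spaces have no cohomology in odd degrees. Therefore each $Q_i$ kills Chern classes and Thom classes of complex vector bundles. In particular, multiplication by a polynomial in Chern classes commutes with all $Q_i$.

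\begin{lem}\label{lem_gysin}
Let $f\colon Y\to X$ be a projective morphism of smooth varieties. Then the Gysin map $f_*$ commutes with every $Q_i$.
\end{lem}
\begin{proof}
Factor $f$ as a closed immersion $Y\to X\times\PP^N$ followed by the projection. The Gysin map of the immersion is multiplication by the Thom class of the normal bundle, followed by excision and the map forgetting supports. The Gysin map of the projection extracts the coefficient of $h^N$, where $h$ is the hyperplane class. Both commute with $Q_i$, since $Q_i$ is a derivation which kills the Thom class and $h$.
\end{proof}

\begin{lem}\label{lem_dickson}
Let $k\geq n\geq 1$. There are symmetric polynomials $D_{k,0},\dots,D_{k,n-1}$ in $\FF_p[U_1,\dots,U_n]$ with the following property. Let $u_1,\dots,u_n$ be mod $p$ Chern classes of complex line bundles on a space, and let $x_1,\dots,x_n$ be classes of degree one with $Q_0x_j=\lambda u_j$ for some $\lambda\in\FF_p$. Then
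\[
Q_k=\sum_{i=0}^{n-1}D_{k,i}(u_1,\dots,u_n)\,Q_i
\]
on the subalgebra generated by the $x_j$ and the $u_j$. For $k=n$ we may take the polynomials defined by
\begin{equation}\label{eq_dickson}
\prod_{w\in\FF_pU_1+\dots+\FF_pU_n}(t-w)=t^{p^n}-\sum_{i=0}^{n-1}D_{n,i}\,t^{p^i}.
\end{equation}
\end{lem}
\begin{proof}
The left side of \eqref{eq_dickson} is an additive polynomial in $t$ with symmetric coefficients, so \eqref{eq_dickson} does define $D_{n,i}$. It gives $U_j^{p^n}=\sum_{i<n}D_{n,i}U_j^{p^i}$ for all $j$. Raising this to the $p$--th power and substituting, we find by induction symmetric polynomials with $U_j^{p^k}=\sum_{i<n}D_{k,i}U_j^{p^i}$ for all $j$. Now $Q_k-\sum_iD_{k,i}Q_i$ is a derivation. It kills each $u_j$, and it kills each $x_j$ because $Q_ix_j=\lambda u_j^{p^i}$ by \eqref{eq_degree_one}.
\end{proof}

\subsection{Classifying Spaces}\label{sec_classifying}
We use two theorems on the cohomology of a compact Lie group $G$.
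\begin{enumerate}
\item\label{fact_venkov} If $G\subseteq U(N)$, then $H^*(BG)$ is a finitely generated module over $H^*(BU(N))=\FF_p[c_1,\dots,c_N]$. This is due to Venkov, see \cite[\S2]{Qu}.
\item\label{fact_detection} A class in $H^*(B\PU(p))$ is zero if its restrictions to all elementary abelian $p$--subgroups are zero. For odd $p$ this is proved by Vavpeti\v{c} and Viruel \cite{VV}. For $p=2$ it is classical, since $\PU(2)\cong \mathrm{SO}(3)$.
\end{enumerate}

\section{An Obstruction to Being a Norm}\label{sec_obstruction}
We begin by expressing corestrictions through Gysin maps of smooth varieties. This is where the possibly singular and non-reduced covers of Theorem \ref{thm_B} are dealt with.

\begin{lem}\label{lem_alteration}
Let $f\colon Y\to X$ be an alteration, let $L/K$ be the extension of function fields, and let $\beta\in\Br(Y)$. Then $\cores_{L/K}(\beta)$ lies in the subgroup $\Br(X)$ of $\Br(K)$, and
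\[
\xi(\cores_{L/K}\beta)=f_*\,\xi(\beta).
\]
\end{lem}
\begin{proof}
Lift $\beta$ to $b\in H^2(Y,\ZZ/m)$, and let $\alpha\in\Br(X)$ be the image of $f_*b$. Over a dense open subset of $X$ the morphism $f$ is finite \'etale. There the Gysin map is the trace, which is induced by the norm $f_*(\bmu_m)\to\bmu_m$. Hence $\alpha=\cores_{L/K}(\beta)$ in $\Br(K)$. Since the Gysin map is defined with integer coefficients, it commutes with $\partial_m$ and with reduction modulo $p$. Thus $\xi(\alpha)=f_*\xi(\beta)$.
\end{proof}

Let $T\to X$ be finite locally free, with $X$ a smooth variety. By flatness, every irreducible component of $T$ dominates $X$. Choose projective resolutions $Y_j$ of the reduced components, with their maps $\nu_j\colon Y_j\to T$ and their function fields $L_j$. Then each $Y_j\to X$ is an alteration. Let $m_j$ be the length of the local ring $A_j$ of $T$ at the generic point of the $j$--th component.

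\begin{lem}\label{lem_finite_flat}
With this notation, $\cores_{T/X}(\beta)=\sum_jm_j\cores_{L_j/K}(\nu_j^*\beta)$ for all $\beta\in\Br(T)$.
\end{lem}
\begin{proof}
We may check this in $\Br(K)$, and $T\times_X\Spec(K)$ is the disjoint union of the $\Spec(A_j)$. The ring $A_j$ has a filtration by ideals with $m_j$ quotients, all isomorphic to $L_j$. Hence, after any base change, the norm of an element of $A_j$ is the $m_j$--th power of the norm of its image in $L_j$. The formula follows on taking cohomology.
\end{proof}

\begin{defn}\label{defn_reducible}
Let $k\geq 2$ and let $Z$ be a topological space. A class $\xi\in H^3(Z)$ is \emph{$k$--reducible} if there are classes $w_1,\dots,w_{k-1}\in H^*(Z)$ with
\begin{equation}\label{eq_reducible}
Q_k\xi=Q_1w_1+\dots+Q_{k-1}w_{k-1}\quad\text{and}\quad Q_0w_1=\dots=Q_0w_{k-1}=0.
\end{equation}
We may assume that $w_i$ is homogeneous of degree $2p^k-2p^i+3$. A Brauer class $\beta$ on a smooth variety is \emph{$k$--reducible} if $\xi(\beta)$ is.
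\end{defn}

The conditions $Q_0w_i=0$ are needed only for $p=2$, see Remark \ref{rems_final}\ref{rem_two}.

\begin{prop}\label{prop_stable}
The $k$--reducible classes form a subgroup of $H^3(Z)$, and their pullbacks under continuous maps are $k$--reducible. If $Y\to X$ is an alteration and $\beta\in\Br(Y)$ is $k$--reducible, then so is $\cores_{L/K}(\beta)\in\Br(X)$.
\end{prop}
\begin{proof}
The equations \eqref{eq_reducible} are linear, so they are preserved by every additive map which commutes with the $Q_i$. This applies to pullbacks and, by Lemma \ref{lem_gysin}, to Gysin maps. The last statement now follows from Lemma \ref{lem_alteration}.
\end{proof}

In practice we verify reducibility as follows.

\begin{lem}\label{lem_criterion}
Let $\xi\in H^3(Z)$ satisfy $Q_0\xi=0$. If $Q_k\xi=\sum_{i=1}^{k-1}d_i\,Q_i\xi$, where the $d_i$ are polynomials in Chern classes of complex vector bundles on $Z$, then $\xi$ is $k$--reducible.
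\end{lem}
\begin{proof}
Take $w_i=d_i\xi$, and use that multiplication by $d_i$ commutes with the Milnor operations.
\end{proof}

\begin{example}\label{ex_kummer}
Let $X$ be the Kummer surface of an abelian surface $J$ and let $p$ be odd. Then $\Br(X)$ has non-zero $p$--torsion. Since $X$ is simply connected, all cyclic algebras on finite \'etale covers of $X$ are split. On the other hand, there is a finite flat morphism $\pi\colon T\to X$ of degree $2$, where $T$ is the blow-up of $J$ in its $2$--torsion points. We have $\Br(T)=\Br(J)$ and $H^2(J)=\bigwedge^2H^1(J)$, so every class of order $p$ on $T$ is a sum of classes of cyclic algebras. A class $\alpha$ of order $p$ on $X$ is the corestriction of $\frac{p+1}{2}\,\pi^*\alpha$. Hence it is a sum of corestrictions of cyclic algebras.
\end{example}

\section{Algebras Which Satisfy the Relation}\label{sec_relation}
Throughout this section $Y$ is a smooth variety.

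\begin{prop}\label{prop_cyclic}
The class of a cyclic algebra on $Y$ is $k$--reducible for all $k\geq2$.
\end{prop}
\begin{proof}
Let the algebra be $(\chi_1,\chi_2)$, of degree $m$. If $p\nmid m$, then $\xi=0$. So assume $p\mid m$. Let $x_j\in H^1(Y)$ be the reduction of $\chi_j$, and let $u_j\in H^2(Y)$ be the reduction of the integral Bockstein of $\chi_j$. Then $u_j$ is the Chern class of a complex line bundle, and $Q_0x_j=(m/p)u_j$. The Bockstein is a derivation modulo $m$, so
\[
\xi=\pm(u_1x_2-x_1u_2).
\]
Since $Q_0\xi=0$, Lemma \ref{lem_dickson} with $n=2$ gives $Q_k\xi=D_{k,1}(u_1,u_2)\,Q_1\xi$. We conclude by Lemma \ref{lem_criterion}.
\end{proof}

\begin{prop}\label{prop_clifford}
The class of the Clifford algebra of a regular quadratic form on $Y$ is $k$--reducible for all $k\geq2$.
\end{prop}
\begin{proof}
The class has order dividing $2$, so we may assume $p=2$. By \ref{sec_algebras} it is enough to show that $Q_0w_2\in H^3(B\bO_n)$ is $k$--reducible. We compute in $\FF_2[x_1,\dots,x_n]$. Since $Q_0^2=0$, Lemma \ref{lem_dickson} for the two variables $x_i,x_j$ gives
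\[
Q_kQ_0(x_ix_j)=D_{k,1}(x_i^2,x_j^2)\,Q_1Q_0(x_ix_j)=Q_1Q_0\big(D_{k,1}(x_i^2,x_j^2)\,x_ix_j\big).
\]
The polynomial $v=\sum_{i<j}D_{k,1}(x_i^2,x_j^2)\,x_ix_j$ is symmetric, so it belongs to $H^*(B\bO_n)$. Summing over $i<j$ yields $Q_k(Q_0w_2)=Q_1(Q_0v)$, and $Q_0v$ is killed by $Q_0$.
\end{proof}

We now turn to algebras of bounded degree, starting with the universal ones.

\begin{prop}\label{prop_universal_degree}
Let $s\geq 1$.
\begin{enumerate}
\item\label{prop_ud_i} The class $\xi_s\in H^3(B\PU(s))$ is $k$--reducible for all sufficiently large $k$.
\item\label{prop_ud_ii} The class $\xi_p$ is $k$--reducible for all $k\geq 2$.
\end{enumerate}
\end{prop}
\begin{proof}
\ref{prop_ud_i}: Conjugation on $\Mat_s(\CC)$ embeds $\PU(s)$ in $U(s^2)$. By \ref{sec_classifying}\ref{fact_venkov}, $H^*(B\PU(s))$ is a noetherian module over $C=\FF_p[c_1,\dots,c_{s^2}]$. The submodule generated by all $Q_i\xi_s$ with $i\geq1$ is therefore generated by those with $1\leq i<k_0$, for some $k_0\geq 2$. For $k\geq k_0$ we get $Q_k\xi_s=\sum_{i=1}^{k_0-1}d_i\,Q_i\xi_s$ with $d_i\in C$, and Lemma \ref{lem_criterion} applies.

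\ref{prop_ud_ii}: Let $c_j$ be the Chern classes of the representation $\Mat_p(\CC)$, and let $E\subseteq\PU(p)$ be an elementary abelian $p$--subgroup with preimage $\widetilde E\subseteq U(p)$. If $\widetilde E$ is abelian, then $E$ lies in a maximal torus, and so $\xi_p|_E=0$.

Suppose that $\widetilde E$ is not abelian, so that the commutator pairing $E\times E\to\bmu_p$ is non-trivial. Every irreducible summand of $\CC^p$ then has dimension at least $p$. Hence $\CC^p$ is irreducible, and the radical of the pairing acts by scalars and is trivial. It follows that $E\cong(\ZZ/p)^2$ and that $\Mat_p(\CC)$ is the regular representation of $E$. The algebra $H^*(BE)$ is generated by classes $x_1,x_2$ of degree one and $u_j=Q_0x_j$. The Chern roots of the regular representation are the elements of $\FF_pu_1+\FF_pu_2$, so comparison with \eqref{eq_dickson} gives
\[
D_{2,1}(u_1,u_2)=-c_{p^2-p}|_E\quad\text{and}\quad D_{2,0}(u_1,u_2)=-(-1)^{p^2-1}c_{p^2-1}|_E.
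\]
By its construction in Lemma \ref{lem_dickson}, $D_{k,1}$ is a polynomial in $D_{2,0}$ and $D_{2,1}$. Thus there is a polynomial $d$ in the $c_j$, independent of $E$, with $d|_E=D_{k,1}(u_1,u_2)$. Since $Q_0\xi_p=0$, Lemma \ref{lem_dickson} shows that $Q_k\xi_p-d\,Q_1\xi_p$ vanishes on $E$.

So this class vanishes on all elementary abelian $p$--subgroups. It is zero by \ref{sec_classifying}\ref{fact_detection}, and Lemma \ref{lem_criterion} applies.
\end{proof}

A class of index $s$ need not be represented by an Azumaya algebra of degree $s$, see \cite{AW}. This does not matter for us, because it is so represented after a blow-up.

\begin{lem}\label{lem_blow_up}
Let $\beta\in\Br(Y)$ have index $s$. There is a birational alteration $g\colon Y'\to Y$ such that $g^*\beta$ is the class of an Azumaya algebra of degree $s$.
\end{lem}
\begin{proof}
Represent $\beta$ by an Azumaya algebra $\cA$ of degree $N$. Let $P\to Y$ be the generalized Severi--Brauer scheme of right ideals of $\cA$ which are locally direct summands of rank $sN$. It is projective over $Y$, and its generic fiber has a rational point because $\beta$ has index $s$. Let $Y'$ be a projective resolution of the closure of such a point. On $Y'$ we have a right ideal $\mathcal I\subseteq g^*\cA$ as above. The algebra of $g^*\cA$--linear endomorphisms of $\mathcal I$ is an Azumaya algebra of degree $s$, and it is Brauer equivalent to $g^*\cA$.
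\end{proof}

\begin{prop}\label{prop_index}
For each $e\geq1$ there is an integer $k(p,e)\geq2$, with $k(p,1)=2$, having the following property. If $Y$ is a smooth variety and the index of $\beta\in\Br(Y)$ is not divisible by $p^{e+1}$, then $\beta$ is $k$--reducible for all $k\geq k(p,e)$.
\end{prop}
\begin{proof}
By Proposition \ref{prop_universal_degree} we can choose $k(p,e)$ such that $\xi_p,\xi_{p^2},\dots,\xi_{p^e}$ are $k$--reducible for all $k\geq k(p,e)$, and we can take $k(p,1)=2$. Replacing $\beta$ by its $p$--primary component does not change $\xi(\beta)$, so we may assume that $\beta$ has index $s=p^j$ with $j\leq e$. If $j=0$ there is nothing to prove. Otherwise, take $g\colon Y'\to Y$ as in Lemma \ref{lem_blow_up}. Then $\xi(g^*\beta)$ is a pullback of $\xi_s$, so $g^*\beta$ is $k$--reducible. Since $g$ is birational, $\beta$ is the corestriction of $g^*\beta$, and we conclude by Proposition \ref{prop_stable}.
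\end{proof}

\section{Classes Which Violate the Relation}\label{sec_examples}
Let $H=H^*(K(\ZZ/p,2))$, let $\iota\in H^2$ be the fundamental class, and let $\fm\subset H$ be the ideal of elements of positive degree. We recall the structure of $H$, due to Serre \cite{Se} and Cartan \cite{Ca}.
\begin{enumerate}
\item If $p$ is odd, $H$ is the free graded commutative algebra on $\iota$, one generator of degree $2p^j+1$ for each $j\geq0$, and one generator of degree $2p^j+2$ for each $j\geq1$.
\item If $p=2$, $H$ is the polynomial algebra on $\iota$ and one generator $z_j$ of degree $2^j+1$ for each $j\geq1$, where $z_1=Q_0\iota$.
\end{enumerate}
Moreover, $H$ is a connected commutative Hopf algebra, and Steenrod operations applied to $\iota$ give primitive elements. In such a Hopf algebra, a primitive element which lies in $\fm^2$ is a $p$--th power \cite[4.21]{MM}. Finally, since the $Q_i$ are derivations, they preserve every power of $\fm$.

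\begin{prop}\label{prop_EM}
The class $\xi=Q_0\iota\in H^3$ is not $k$--reducible for any $k\geq2$.
\end{prop}
\begin{proof}
The class $Q_k\xi$ is primitive of degree $2p^k+2$. It is not zero, because the map $B(\ZZ/p)^2\to K(\ZZ/p,2)$ defined by $x_1x_2$ pulls it back to $u_1u_2^{p^k}-u_1^{p^k}u_2$. Suppose that we have classes $w_i$ of degree $2p^k-2p^i+3$ as in \eqref{eq_reducible}.

First let $p$ be odd. As $p\nmid 2p^k+2$, the class $Q_k\xi$ is not a $p$--th power, and so $Q_k\xi\notin\fm^2$. The degree of $w_i$ is odd. It is the degree of a generator only if $p^k-p^i+1$ is a power of $p$, which is impossible since this number is larger than $1$ and congruent to $1$ modulo $p$. Hence $w_i\in\fm^2$ and $Q_iw_i\in\fm^2$ for all $i$, a contradiction.

Now let $p=2$. There is no generator of degree $2^{k+1}+2$, so $Q_k\xi=z^2$ for some $z$ of degree $2^k+1$. Since $H\otimes H$ is reduced, $z$ is primitive. Its degree is odd, so it is not a square, and therefore $z\notin\fm^2$. As $H$ is a polynomial ring, this gives
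\[
Q_k\xi\notin\fm^3.
\]
We obtain a contradiction by showing that each $w_i$ lies in $\fm^3$. Its degree $2^{k+1}-2^{i+1}+3$ is at least $7$ and congruent to $3$ modulo $4$, so it is not the degree of a generator. A product of two generators which has odd degree is of the form $\iota z_j$, of degree $2^j+3$. This equals the degree of $w_i$ only for $i=k-1$ and $j=k$. Thus $w_i\in\fm^3$ for $i<k-1$, and $w_{k-1}\equiv\epsilon\,\iota z_k$ modulo $\fm^3$ for some $\epsilon\in\FF_2$. The class $Q_0z_k$ has even degree larger than $2$, so it lies in $\fm^2$. Therefore
\[
0=Q_0w_{k-1}\equiv\epsilon\,(z_1z_k+\iota\,Q_0z_k)\equiv\epsilon\,z_1z_k\pmod{\fm^3},
\]
which forces $\epsilon=0$.
\end{proof}

To pass to varieties we use Appendix \ref{app_varieties}. As there, we call a continuous map a \emph{$d$--approximation} if the induced map on mod $p$ cohomology is bijective in degrees less than $d$ and injective in degree $d$.

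\begin{lem}\label{lem_approx}
Let $d=2p^k+2$, let $g\colon Z'\to Z$ be a $d$--approximation, and let $\xi\in H^3(Z)$. If $g^*\xi$ is $k$--reducible, then so is $\xi$.
\end{lem}
\begin{proof}
The classes $w_i$ in \eqref{eq_reducible} have degree at most $d-3$, so they lift to $Z$. All the equations \eqref{eq_reducible} are in degrees at most $d$, where $g^*$ is injective, so they hold for the lifts.
\end{proof}

\begin{prop}\label{prop_examples}
Let $k\geq2$ and $d=2p^k+2$. There is a smooth affine variety, and also a smooth projective variety, of dimension $d$ with a Brauer class of order $p$ which is not $k$--reducible.
\end{prop}
\begin{proof}
Lemma \ref{lem_affine_model} provides a smooth affine variety $V$, a class $\gamma\in H^2(V)$, and maps
\[
K(\ZZ/p,2)\xleftarrow{\ a\ }Z\xrightarrow{\ b\ }V(\CC)
\]
such that $a$ is a $d$--approximation and $a^*\iota=b^*\gamma$. By Proposition \ref{prop_EM} and Lemma \ref{lem_approx}, the class $b^*Q_0\gamma$ is not $k$--reducible, and hence neither is $Q_0\gamma$. Let $\alpha\in\Br(V)$ be the image of $\gamma$. Then $p\alpha=0$ and $\xi(\alpha)=Q_0\gamma$. Multiplying $V$ by an affine space, we may assume $\dim V\geq d$. By Lemmas \ref{lem_lefschetz} and \ref{lem_approx}, the restriction of $\alpha$ to a suitable smooth closed subvariety of dimension $d$ is not $k$--reducible. In particular it is not zero, so it has order $p$. This gives the affine example.

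For the projective example, represent $\alpha$ by an Azumaya algebra of degree $N$ on $V$ and put $G=\GL_N/\bmu_p$. The extension $1\to\bmu_p\to\GL_N\to G\to1$ defines a class $\gamma_G\in H^2(BG)$. For any $G$--torsor, the pullback of $\gamma_G$ maps to the Brauer class of the associated Azumaya algebra. The obstruction to lifting our $\PGL_N$--torsor on $V$ to a $G$--torsor is $p\alpha=0$, so such a lift exists. Its classifying map pulls $Q_0\gamma_G$ back to $\xi(\alpha)$. Hence $Q_0\gamma_G$ is not $k$--reducible.

The group $G$ is reductive with a center of positive dimension. By Lemma \ref{lem_projective_model} there is a $G$--torsor on a smooth projective variety $X$ of dimension $d$ whose classifying map is a $d$--approximation. The associated Brauer class is killed by $p$, and it is not $k$--reducible by Lemma \ref{lem_approx}.
\end{proof}

\subsection{Proof of Theorems \ref{thm_A} and \ref{thm_B}}\label{sec_proofs}
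Let $k=k(p,e)$ be as in Proposition \ref{prop_index}, and let $X$ and $\alpha\in\Br(X)$ be one of the two examples of Proposition \ref{prop_examples}. For $e=1$ we have $k=2$ and $\dim X=2p^2+2$.

For Theorem \ref{thm_A} we take the projective example and $K=\CC(X)$. Let $L/K$ be finite and let $\beta\in\Brnr(L)$ have index not divisible by $p^{e+1}$. By resolution of singularities there is an alteration $Y\to X$ with function field $L$. Then $Y$ is projective, so $\beta\in\Br(Y)$. By Propositions \ref{prop_index} and \ref{prop_stable}, $\cores_{L/K}(\beta)$ is $k$--reducible, and so is any sum of such classes. Since $\alpha$ is not $k$--reducible, it is not such a sum.

For Theorem \ref{thm_B} we take either example and let $\cA$ be an Azumaya algebra representing $\alpha$. Let $T\to X$ be finite locally free and let $\cB$ be one of the algebras listed in the theorem. By Lemma \ref{lem_finite_flat}, $\cores_{T/X}[\cB]$ is an integral combination of corestrictions of the classes $[\nu_j^*\cB]$ along alterations $Y_j\to X$. Each $\nu_j^*\cB$ is an algebra of the same kind as $\cB$, and its index divides its degree. So its class is $k$--reducible by Proposition \ref{prop_index}, \ref{prop_cyclic} or \ref{prop_clifford}. By Proposition \ref{prop_stable}, the subgroup in the theorem consists of $k$--reducible classes, and so it does not contain $\alpha$.\qed

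\begin{remarks}\label{rems_final}
\begin{enumerate}
\item[]
\item The examples are stable under alterations $g\colon X'\to X$ of degree $m$ prime to $p$. Indeed, if $g^*\alpha$ were $k$--reducible, then its corestriction $m\alpha$ would be, and hence so would $\alpha$.
\item\label{rem_two} For $p=2$ and $k=2$, the class $Q_1\iota$ has degree $5$ and one has $Q_2Q_0\iota=(Q_1\iota)^2=Q_1(\iota\cdot Q_1\iota)$. So Proposition \ref{prop_EM} would be false without the conditions $Q_0w_i=0$ in Definition \ref{defn_reducible}.
\end{enumerate}
\end{remarks}

\section{Higher Degrees}\label{sec_higher}
Let $f\colon T\to X$ be finite locally free, with $X$ a smooth variety. The trace $\tr_{T/X}\colon H^n(T)\to H^n(X)$ of \cite[XVII, 6.2]{SGA4} is induced by the map of sheaves $f_*\FF_p\to\FF_p$ which adds the values at the points of a fiber, each weighted by its multiplicity. We keep the notation $\nu_j\colon Y_j\to T$ and $m_j$ of Lemma \ref{lem_finite_flat}.

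\begin{lem}\label{lem_trace}
We have $\tr_{T/X}=\sum_jm_j\,(f\nu_j)_*\circ\nu_j^*$. In particular, the trace commutes with every $Q_i$.
\end{lem}
\begin{proof}
The Gysin map of $f\nu_j$ is induced by a morphism $R(f\nu_j)_*\FF_p\to\FF_p$ in the derived category of sheaves on $X(\CC)$. Since $f$ is finite, $Rf_*\FF_p=f_*\FF_p$. So the right side is induced by a morphism $f_*\FF_p\to\FF_p$ in the derived category, which is simply a map of sheaves. It agrees with the trace over a dense open set on which the reduced scheme of $T$ is \'etale and the resolutions are isomorphisms. The image of the difference is a subsheaf of a constant sheaf which vanishes on a dense open set, and so it is zero. The last statement follows from Lemma \ref{lem_gysin}.
\end{proof}

Call a class $\gamma\in H^n(Z)$ \emph{weakly $k$--reducible} if $Q_k\gamma\in\sum_{i=0}^{k-1}Q_iH^*(Z)$. Such classes form a subgroup which is preserved by pullbacks and, by Lemma \ref{lem_trace}, by traces. As in Lemma \ref{lem_approx}, weak $k$--reducibility of a class of degree $n$ can be tested after pullback along a $(2p^k+n-1)$--approximation.

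\begin{lem}\label{lem_EM_higher}
For $n\geq2$ and $k\geq1$, the fundamental class $\iota$ of $K(\ZZ/p,n)$ is not weakly $k$--reducible.
\end{lem}
\begin{proof}
Let $x$ generate $H^1(B\ZZ/p)$, put $u=Q_0x$, and let $\sigma$ denote the $(n-1)$--fold suspension isomorphism. Consider the map $g\colon\Sigma^{n-1}B\ZZ/p\to K(\ZZ/p,n)$ with $g^*\iota=\sigma x$. The cohomology of $K(\ZZ/p,n)$ is generated as an algebra by Steenrod operations applied to $\iota$, and products of classes of positive degree vanish on a suspension. So in positive degrees the image of $g^*$ is the Steenrod module generated by $\sigma x$. This module is spanned by $\sigma x$ and the classes $\sigma u^{p^j}$ for $j\geq0$, and the image of $Q_i$ on it is spanned by $\sigma u^{p^i}$. Since $g^*Q_k\iota=\pm\sigma u^{p^k}$, the class $Q_k\iota$ is not in the sum of the images of $Q_0,\dots,Q_{k-1}$.
\end{proof}

If $G$ is a complex linear algebraic group, $\gamma\in H^n(BG)$, and $P$ is a $G$--torsor on $T$, we write $\gamma(P)\in H^n(T)$ for the pullback of $\gamma$ under the classifying map.

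\begin{thm}\label{thm_higher}
Let $n\geq2$.
\begin{enumerate}
\item\label{thm_higher_i} There is a smooth affine variety $X$ of dimension $2p^n+n-1$ such that $H^n(X)$ is not generated by the classes $\tr_{T/X}(x_1\cup\dots\cup x_n)$, where $T\to X$ is finite locally free and $x_1,\dots,x_n\in H^1(T)$.
\item\label{thm_higher_ii} Let $G_1,\dots,G_m$ be complex linear algebraic groups and let $\gamma_j\in H^n(BG_j)$. There is a smooth affine variety $X$ such that $H^n(X)$ is not generated by the classes $\tr_{T/X}(\gamma_j(P))$, where $T\to X$ is finite locally free and $P$ is a $G_j$--torsor on $T$.
\end{enumerate}
\end{thm}
\begin{proof}
For any $k\geq1$, Lemmas \ref{lem_EM_higher}, \ref{lem_affine_model} and \ref{lem_lefschetz} give a smooth affine variety of dimension $2p^k+n-1$ with a class of degree $n$ which is not weakly $k$--reducible, exactly as in the first part of the proof of Proposition \ref{prop_examples}. It remains to choose $k$ so that the proposed generators are weakly $k$--reducible. For this it suffices to treat the classes on $T$, before taking traces.

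\ref{thm_higher_i}: Let $\gamma=x_1\cup\dots\cup x_n$ and $u_j=Q_0x_j$. By Lemma \ref{lem_dickson} we have $Q_n\gamma=\sum_{i<n}Q_i\big(D_{n,i}(u_1,\dots,u_n)\gamma\big)$. So we can take $k=n$.

\ref{thm_higher_ii}: The space $BG_j$ is homotopy equivalent to the classifying space of a maximal compact subgroup of $G_j(\CC)$. By \ref{sec_classifying}\ref{fact_venkov}, its cohomology is a noetherian module over a ring of Chern classes. Hence for all large $k$ we have $Q_k\gamma_j=\sum_{i<k}d_i\,Q_i\gamma_j=\sum_{i<k}Q_i(d_i\gamma_j)$, where the $d_i$ are polynomials in Chern classes. We choose one $k$ which works for all $j$.
\end{proof}

\appendix
\section{Varieties with Prescribed Cohomology}\label{app_varieties}
The lemmas in this appendix are standard consequences of theorems of Gabber, Lefschetz and Ekedahl. Recall that a continuous map is a \emph{$d$--approximation} if the induced map on mod $p$ cohomology is bijective in degrees less than $d$ and injective in degree $d$. A composite of $d$--approximations is a $d$--approximation.

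\begin{lem}\label{lem_affine_model}
Let $d\geq n\geq2$. There is a smooth affine variety $V$, a class $\gamma\in H^n(V)$, a space $Z$, and continuous maps $a\colon Z\to K(\ZZ/p,n)$ and $b\colon Z\to V(\CC)$ such that $a$ is a $d$--approximation and $a^*\iota=b^*\gamma$.
\end{lem}
\begin{proof}
The space $K(\ZZ/p,n)$ has a CW model with finite skeleta. Let $Z$ be a connected finite simplicial complex homotopy equivalent to its $(d+1)$--skeleton, and let $a$ be the resulting map. Number the vertices from $0$ to $N$ and realize $Z$ inside the standard simplex in the affine space $\Spec(R)$, where $R=\CC[t_0,\dots,t_N]/(\sum t_i-1)$. Let $\Delta=\Spec(R/I)$ be the union of the affine spans of the simplices of $Z$. These spans intersect in the same pattern as the simplices, and all their non-empty intersections are contractible. By the Mayer--Vietoris sequence, $H^*(\Delta)\to H^*(Z)$ is an isomorphism. So $a^*\iota$ comes from a class in $H^n(\Delta)$.

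Let $R^h$ be the henselization of $R$ along $I$. Gabber's affine analogue of proper base change \cite{Ga} says that $H^n_{\text{\'et}}(R^h,\FF_p)\to H^n_{\text{\'et}}(R/I,\FF_p)$ is an isomorphism. The ring $R^h$ is a filtered colimit of \'etale $R$--algebras $R'$ with $R'/IR'=R/I$, so our class extends to $\Spec(R')$ for one of them. Let $V$ be the connected component of $\Spec(R')$ containing $\Delta$, let $\gamma$ be the extended class, and let $b$ be the composite $Z\subseteq\Delta(\CC)\subseteq V(\CC)$.
\end{proof}

\begin{lem}\label{lem_lefschetz}
Let $V$ be a smooth affine or projective variety with $\dim V\geq d\geq 1$. There is a smooth closed subvariety $X\subseteq V$ of dimension $d$ such that $X(\CC)\to V(\CC)$ is a $d$--approximation.
\end{lem}
\begin{proof}
If $W$ is a smooth quasi-projective variety of dimension $m$ and $W'$ is a general hyperplane section, then $W'$ is smooth and the pair $(W(\CC),W'(\CC))$ is $(m-1)$--connected \cite[Part II, 1.2]{GM}. So the inclusion is an $(m-1)$--approximation. We apply this $\dim V-d$ times.
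\end{proof}

\begin{lem}\label{lem_projective_model}
Let $G$ be a complex reductive group whose center has positive dimension, and let $d\geq1$. There is a $G$--torsor on a smooth projective variety $X$ of dimension $d$ whose classifying map $X(\CC)\to BG$ is a $d$--approximation.
\end{lem}
\begin{proof}
Ekedahl \cite{Ek} shows that, for such a group and every integer $m$, there is a $G$--torsor on a smooth projective variety $V$ whose classifying map is an isomorphism on cohomology in degrees at most $m$. We take $m>2d$. The center of $G$ has positive dimension, so $H^{2d}(BG)\neq0$, and hence $\dim V\geq d$. Now apply Lemma \ref{lem_lefschetz}.
\end{proof}

\end{document}
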